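\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\fa{\mathfrak a}
\def\bc{\mathbb C}
\def\br{\mathbb R}
\def\Gm{\mathbb G_m}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cP{\mathcal P}
\def\n{\mathbf n}
\def\m{\mathbf m}
\def\Del{\Delta}
\def\lam{\lambda}
\def\ome{\omega}
\def\Re{\operatorname{Re}}
\def\dv{\operatorname{div}}

\begin{document}

\title[Zeta functions of invariant ideals]
{Igusa zeta functions of invariant ideals and the strong
monodromy conjecture}
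\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Igusa zeta function, Bernstein--Sato polynomial,
multiplicity free action, spherical variety, bounded symmetric domain,
Chevalley restriction, Jack symmetric polynomials, Cayley identity}

\begin{abstract}
Let $V$ be a multiplicity free representation of a connected reductive
group $G$, or more generally a smooth spherical variety, and let $\fa$ be
any $G$-invariant ideal. We prove the strong monodromy conjecture for
$\fa$: the real part of each pole of its $p$-adic zeta function is a root
of its Bernstein--Sato polynomial. The Rees algebra of $\fa$ is again
multiplicity free, and we restrict both problems to slices indexed by the
faces of its weight cone. A pole forces a linear relation on one of the
slices, and the radial part of the Bernstein--Sato equation turns that
relation into a root. When $V$ is the Jordan triple of a bounded symmetric
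domain, irreducible or not, we determine the cone by using the Jack
polynomials, and we prove also that the order of the pole does not exceed
the multiplicity of the root.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fa=(f_1,\dots,f_M)$ be a nonzero ideal of polynomials with rational
coefficients on a vector space $V$. For a $p$-adic field $F$ and a test
function $\varphi$ the Igusa zeta function is
$$
\zeta_{\fa}(s,\varphi)=\int_{V(F)}\varphi(x)\max_i|f_i(x)|^s\,dx .
$$
Its poles govern the growth of the number of solutions of the congruences
$f_i\equiv0$. The Bernstein--Sato polynomial $b_{\fa}(s)$ is defined
instead by a differential equation over $\bc$ \cite{BMS}. Igusa's strong
monodromy conjecture, formulated for ideals in \cite{HMY} and \cite{Mu},
predicts for large $p$ that
\begin{itemize}
\item[(A)] if $s_1$ is a pole of $\zeta_{\fa}$ then $\Re s_1$ is a root
of $b_{\fa}$;
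\item[(B)] the multiplicity of this root is at least the order of the pole.
\end{itemize}
The conjecture is open in general. Known cases include plane curves
\cite{Loeser} and hyperplane arrangements \cite{DY}, \cite{Wu}. In this
paper we study it for ideals having a large group of symmetries.

Suppose that a connected reductive group $G$ acts on $V$ and that the
polynomials on $V$ decompose under $G$ with multiplicity one. For a torus
acting diagonally the invariant ideals are the monomial ideals. For
rectangular, symmetric or skew-symmetric matrices they are the ideals
studied in \cite{DEP} and their analogues; among them are all sums,
products, intersections and symbolic powers of ideals of minors or
Pfaffians. Assertion (A) was proved for the relative invariants of
irreducible regular prehomogeneous spaces by Kimura, Sato and Zhu
\cite{KSZ}, and for monomial ideals by Howald, Musta\c t\u a and Yuen
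\cite{HMY}. Its version for the topological zeta function was proved for
maximal minors and sub-maximal Pfaffians by L\H orincz, Raicu, Walther and
Weyman \cite{LRWW}, and recently for the symmetric determinant in
\cite{LZ} and \cite{Doan}. For minors of other sizes see \cite{Docampo}
and \cite{CZ}, the latter on the weaker conjecture about eigenvalues of the
monodromy. The proofs in \cite{LRWW}, \cite{LZ} and \cite{Doan} compare
explicit formulas for the two sides. For a general invariant ideal no
formula for $b_{\fa}$ is available.

We prove (A) for every invariant ideal on every multiplicity free space,
for all primes $p$ and all test functions (Theorem \ref{main}). The same
proof applies to all smooth spherical varieties; see the Appendix. We prove
(B) for every invariant ideal on the Jordan triple of a bounded symmetric
domain (Theorem \ref{main-herm}). This covers the matrix spaces above, the
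quadrics, the two exceptional triples, and all their products. We are not
aware of an earlier proof of (B) even for monomial ideals. For the
remaining multiplicity free spaces we do not prove (B), and we do not treat
the motivic zeta function.

The method has a parallel in Zhang's work \cite{Z} on the branching of
holomorphic representations. There the Cayley--Capelli operator, which is
the Bernstein--Sato operator of the determinant, is studied through the
multiplicity free decomposition and the Chevalley restriction. On the
Cartan subspace it becomes a product of commuting first order operators,
its eigenvalue is a product of linear forms in the signature, and the
invariant eigenfunctions are Jack polynomials, which we use in Section 6.
For an ideal with several
generators we have no explicit operator to factorize. We work with
the Rees algebra instead, and use only first order
operators. Each face $\cF$ of the weight cone of this algebra gives maps
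$$
\begin{CD}
V @<<< Y @<<< Z_{\cF} @>>> Z_{\cF}/\!/[L,L],
\end{CD}
$$
where $Y$ is the deformation to the normal cone of $\fa$, $Z_{\cF}$ is a
slice with an action of a Levi subgroup $L$, and the last term is a toric
variety. On $Z_{\cF}$ there are commuting first order operators, diagonal
in the multiplicity free decomposition. Each of them gives a linear form in
$s$. We show that a pole can be created on the slice only if all these
forms vanish, and that the generic part of the slice is then homogeneous.
Averaging over a compact real form of $[L,L]$ carries the Bernstein--Sato
equation down to the toric variety, where the root is found by positivity.
For the determinant the roots so obtained are exactly those of the linear
factors in the Cayley identity; see Example \ref{example}.

Several ingredients are classical. The idea that a $p$-adic residue
supported on an orbit forces an identity between characters is due to Igusa
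\cite{Igusa} and is the starting point of \cite{KSZ}. The detection of
roots by poles of period integrals goes back to Malgrange and is used in
\cite{Loeser}. The deformation to the normal cone is related to $b_{\fa}$
in \cite[Proposition 2.7]{BMS}, and the slices are those of Brion, Luna and
Vust \cite{BLV}. See also \cite{CZ2} for the root $-n/d$ of a homogeneous
ideal.

Section 2 contains the definitions and transfers the zeta function to $Y$.
The slices and their first order operators are introduced in Section 3. We
locate the poles in Section 4 and the roots in Section 5. Section 6 deals
with bounded symmetric domains and multiplicities. The following symbols
are used throughout.

\begin{itemize}
\item $F$: a $p$-adic field, with uniformizer $\varpi$ and $|\varpi|=q^{-1}$.
\item $\cR$: the extended Rees algebra, $Y$ its spectrum, $\tau$ the
deformation parameter. A superscript $\circ$ denotes the open set
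$\tau\ne0$.
\item $\Gamma$: the weight monoid of $\cR$; $\cK$ the cone it spans;
$\Del_\lam$ the eigenfunction of weight $\lam$.
\item $\cF$: a face of $\cK$, with linear span $\br\cF$.
\item $Z=Z_{\cF}$: the slice; $L$ its Levi subgroup, $\ome_Z$ its volume
form, $O$ its core.
\item $N(\nu)$, $A(\nu)$: the degrees of $\tau$ and $\ome_Z$ for a grading
$\nu$.
\end{itemize}

\section{Zeta functions and Bernstein--Sato polynomials}

Let $F$ be a finite extension of $\mathbb Q_p$, and fix an embedding of
fields $F\subset\bc$. Let $G$ be a split connected reductive group over
$F$, with a Borel subgroup $B$ and a split maximal torus in $B$. Levi
subgroups are taken to contain this torus. An \emph{eigenfunction} of
weight $\lam$ is a nonzero function with $\Del(bx)=\lam(b)\Del(x)$ for
$b\in B$. A \emph{semi-invariant} is an eigenfunction of the whole group.
Characters are written additively. An irreducible $G$-module stays
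irreducible over $\bc$, and is spanned by the $G(F)$-translates of its
$B$-stable line.

Let $X$ be a smooth, geometrically irreducible affine $G$-variety. We
assume that $F[X]$ is multiplicity free and that $X$ has a nowhere
vanishing semi-invariant top form $\ome_X$. Let $\fa\ne0$ be a
$G$-invariant ideal, with arbitrary generators $f_1,\dots,f_M$. The main
example is a multiplicity free space $X=V$. A complex multiplicity free
space has a split form over $\mathbb Q$. Each of its invariant ideals is a
sum of irreducible components and is therefore defined over $\mathbb Q$, so
that our assumptions hold for every $F$.

Test functions on $p$-adic spaces are locally constant with compact
support. We put
$$
\zeta_{\fa}(s,\varphi)=\int_{X(F)}\varphi\,\max_i|f_i|^s\,|\ome_X| .
$$

Let $\cD$ be the ring of algebraic differential operators on
$X_{\bc}\times\bc^M$, the coordinates on $\bc^M$ being $t_1,\dots,t_M$.
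Give $t_i$ degree $1$ and $\partial_{t_i}$ degree $-1$. For a vector field
$\eta$ on $X$ put $\hat\eta=\eta+\sum_i\eta(f_i)\partial_{t_i}$, and let
$\mathcal J$ be the left ideal generated by the $t_i-f_i$ and the
$\hat\eta$. By \cite[2.4]{BMS}, $b_{\fa}$ is the monic polynomial of least
degree such that
\begin{equation}\label{def-b}
b_{\fa}\Big(-\sum_i\partial_{t_i}t_i\Big)\in P+\mathcal J
\end{equation}
for some sum $P$ of operators of positive degree. It exists, does not
depend on the generators, and has rational roots.

The extended Rees algebra is
$$
\cR=F[X][\tau,\fa\tau^{-1}]\subset F[X][\tau,\tau^{-1}].
$$
Let $\Gm$ act by scaling $\tau$. Then $\cR$ is a multiplicity free module
for $G\times\Gm$, and from now on weights refer to this group. We denote
the weight of $\tau$ also by $\tau$. The functions $t_i=f_i/\tau$ and
$\tau$ embed $Y=\operatorname{Spec}\cR$ as a closed subvariety of
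$$
\mathbb A=X\times\mathbb A^M\times\mathbb A^1 .
$$
In general $Y$ is singular, but $Y^\circ=X\times\Gm$ is smooth and carries
the semi-invariant volume form $\ome=\ome_X\wedge d\tau/\tau$. For a test
function $\Phi$ on $Y(F)$ let
$$
\zeta_Y(s,\Phi)=\int_{Y^\circ(F)}\Phi\,|\tau|^s\,|\ome| .
$$

\begin{lemma}\label{zeta-Y}
The integral converges for $\Re s>0$. It is a rational function of
$q^{-s}$, with poles of order at most $\dim Y$. For each $\varphi$ there is
a $\Phi$ with $\zeta_{\fa}(s,\varphi)=\zeta_Y(s,\Phi)$.
\end{lemma}

\begin{proof}
The point $x$ and the number $\tau$ remain in compact sets on the support
of $\Phi$, which gives the convergence. Take a resolution of $Y$ over $F$
which is an isomorphism over $Y^\circ$ and on which $\tau=0$ has normal
crossings. The divisor of $\ome$ is supported on $\tau=0$. Thus the
integral is a finite sum of monomial integrals, and the second assertion
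follows. Finally let $\Phi$ be $(1-q^{-1})^{-1}\varphi(x)$ times the
characteristic function of $\max_i|t_i|=1$. On that set
$|\tau|=\max_i|f_i(x)|$. So $\Phi$ has compact support, and integration
over $\tau$ gives the last assertion.
\end{proof}

\section{Restriction to the slices}

We shall use the local structure theorem in the following form. It is
proved in \cite[Section 1]{BLV} for the dual of the irreducible module
generated by $\Del$, and the general case is obtained by pulling back; see
also \cite[Section 4]{Tim}.

\begin{theorem}\label{lst}
Let a split connected reductive group act on an affine variety $Z$, and let
$\Del$ be an eigenfunction. Let $LU$ be the Levi decomposition of the
stabilizer of the line $F\Del$, and let $\mathfrak u^-$ be the opposite
nilradical. The equations $\xi\Del=0$, $\xi\in\mathfrak u^-$, define an
$L$-stable closed subvariety $Z'$ of $Z_\Del=\{\Del\ne0\}$, and the action
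map $U\times Z'\to Z_\Del$ is an isomorphism. In particular
$F[Z']\cong F[Z_\Del]^U$.
\end{theorem}

Let $\Gamma$ be the set of weights of the eigenfunctions in $\cR$. It is a
finitely generated monoid \cite{Gr}, and it spans a rational polyhedral
cone $\cK$. For $\lam\in\Gamma$ the eigenfunction $\Del_\lam$ is unique up
to a constant.

Let $\cF$ be a face of $\cK$ and choose $\delta\in\Gamma$ in its relative
interior. If $\lam\in\Gamma\cap\cF$, then $k\delta=j\lam+\mu$ for some
integers $j,k\ge1$ and some $\mu\in\Gamma$. Hence $\Del_\lam$ divides a
power of $\Del_\delta$. Since $\Gamma$ lies in one closed Weyl chamber,
every simple coroot orthogonal to $\delta$ is orthogonal to $\lam$.
Consequently the open set $Y_{\Del_\delta}$ and the stabilizer $LU$ of the
line $F\Del_\delta$ depend only on $\cF$. Theorem \ref{lst} gives the
\emph{slice} $Z=Z_{\cF}$, with
\begin{equation}\label{chart}
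Y_{\Del_\delta}\cong U\times Z,\qquad F[Z]=\cR[\Del_\delta^{-1}]^U .
\end{equation}
The function $\tau$ and the form $\ome$ are $U$-invariant. Thus $\tau$ is a
function on $Z$, the open set $Z^\circ$ is smooth, and
$\ome=du\wedge\ome_Z$. Here $du$ is an invariant form on $U$ and $\ome_Z$
is a volume form on $Z^\circ$ satisfying
$$
l^*\ome_Z=\chi(l)\,\ome_Z,\qquad l\in L,
$$
for a character $\chi$. For the smallest face, $Z$ is $Y$ itself.

\begin{lemma}\label{slices}
{\rm(i)} The $L$-modules $F[Z]$ and $F[Z^\circ]$ are multiplicity free. The
eigenfunctions in $F[Z]$ are the multiples of
$\Del_\lam/\Del_\delta^k$, $\lam\in\Gamma$, $k\ge0$. Such a function is a
unit if and only if $\lam\in\cF$. It is then semi-invariant, and the
weights of these units span $\br\cF$.

{\rm(ii)} If $\lam\in\Gamma\setminus\cF$, then the open set
$\Del_\lam\ne0$ in $Z_{\cF}$ is isomorphic to $U'\times Z_{\cF'}$, where
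$U'$ is a unipotent group and $\cF'\supsetneq\cF$. The isomorphism
preserves $\tau$, and takes the volume form to a constant multiple of
$du'\wedge\ome_{Z_{\cF'}}$.
\end{lemma}

\begin{proof}
By (\ref{chart}) the eigenfunctions for $L$ on $Z$ are the eigenfunctions
for $G\times\Gm$ in $\cR[\Del_\delta^{-1}]$. This gives their form and
their uniqueness, and the same holds after inverting $\tau$. If
$\Del_\lam$ is a unit, its inverse is an eigenfunction. Then $\lam+\mu$ is
a multiple of $\delta$ for some $\mu\in\Gamma$, so that $\lam\in\cF$. The
converse and the semi-invariance were observed above.

For (ii) apply Theorem \ref{lst} to $L$, $Z$ and $\Del_\lam$. The new slice
has coordinate ring $\cR[\Del_{\delta+\lam}^{-1}]^{UU'}$, and $UU'$ is the
unipotent radical attached to $\delta+\lam$. Take for $\cF'$ the smallest
face containing $\delta+\lam$.
\end{proof}

\begin{definition}\label{resonant}
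The \emph{core} $O\subset Z$ is the common zero set of those irreducible
components of $F[Z]$ whose eigenfunction is not a unit. Let $s_0\in\br$.
The face $\cF$ is \emph{resonant} at $s_0$ if $\tau\notin\cF$ and
\begin{itemize}
\item[(R1)] $L(\bc)$ acts transitively on $Z^\circ(\bc)$,
\item[(R2)] $\chi+s_0\tau\in\br\cF$.
\end{itemize}
It is \emph{critical} at $s_0$ if in addition $O(\bc)\ne\emptyset$.
\end{definition}

We come to the first order operators. A \emph{grading} $\nu$ is an action
of $\Gm$ on $Z^\circ_{\bc}$ commuting with $L$. By multiplicity one it acts
by a character on each irreducible component of $\bc[Z^\circ]$. Hence it
preserves $\bc[Z]$, and it defines an action on $Z$ over $F$. The
infinitesimal generators of the gradings thus commute with each other, and
their eigenvalues are linear in the weight. The ratio
$\nu(c)^*\ome_Z/\ome_Z$ is an $L$-invariant function, hence a constant.
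So there are integers $N(\nu)$ and $A(\nu)$ with
\begin{equation}\label{AN}
\nu(c)^*\tau=c^{N(\nu)}\tau,\qquad \nu(c)^*\ome_Z=c^{A(\nu)}\ome_Z .
\end{equation}
We call $\nu$ \emph{transversal} if it fixes all those eigenfunctions which
are units on $Z$. A transversal grading fixes $O$ pointwise, since it fixes
the components spanned by units and preserves all the others, which vanish
on $O$.

\begin{lemma}\label{gradings}
Suppose $\tau\notin\cF$. Then there is a transversal grading with
$N(\nu)\ne0$. If
\begin{equation}\label{linear}
A(\nu)+s_0N(\nu)=0
\end{equation}
for all transversal gradings, then $\cF$ is resonant at $s_0$.
\end{lemma}

\begin{proof}
A central cocharacter $\nu$ of $L$ orthogonal to $\cF$ is a transversal
grading, with $N(\nu)=\langle\nu,\tau\rangle$ and
$A(\nu)=\langle\nu,\chi\rangle$. Over $\mathbb Q$ the central cocharacters
are dual to the characters of $L$. Since $\tau\in\cK\setminus\cF$ we have
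$\tau\notin\br\cF$, which gives the first assertion. The same duality shows
that (\ref{linear}) implies (R2).

The variety $Z^\circ_{\bc}$ is smooth and affine, and its $L$-invariant
functions are constant. By Luna's theorem \cite[III.1, Corollaire 2]{Luna}
it is a homogeneous vector bundle $L\times^HE$ over its closed orbit $L/H$.
Let $\nu$ be scalar multiplication in the fibres. This is a grading. A
nowhere vanishing function is constant along the fibres, so $\nu$ is
transversal and $N(\nu)=0$. Evaluating (\ref{AN}) at a point of the zero
section we find $A(\nu)=\dim E$. Thus (\ref{linear}) forces $E=0$, which is
(R1).
\end{proof}

\section{Poles of the zeta function}

For a test function $\Phi$ on $Z_{\cF}(F)$ put
$$
\zeta_{\cF}(s,\Phi)=\int_{Z^\circ(F)}\Phi\,|\tau|^s\,|\ome_Z| .
$$
By (\ref{chart}) this is one of the integrals in Lemma \ref{zeta-Y}. Fix
$s_1\in\bc$ and write $s_0=\Re s_1$. Let $k(\cF)\ge0$ be the largest order
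of a pole of $\zeta_{\cF}(s,\Phi)$ at $s_1$, as $\Phi$ varies. Let
$k'(\cF)$ be the maximum of $k(\cF')$ over the faces $\cF'\supsetneq\cF$,
with $k'(\cK)=0$.

\begin{proposition}\label{step}
We have $k(\cF)\le k'(\cF)+1$. If $\cF$ is not critical at $s_0$ then
$k(\cF)\le k'(\cF)$.
\end{proposition}

\begin{proof}
If $\tau\in\cF$ then $\tau$ is a unit and $\zeta_{\cF}$ is entire. So let
$\tau\notin\cF$.

Suppose first that $\Phi$ vanishes on $O(F)$. Being locally constant, it is
supported in the complement of $O(F)$. At each point of this complement
some component with a non-unit eigenfunction does not vanish. Hence the
complement is covered by the $L(F)$-translates of the sets
$\Del_\lam\ne0$, $\lam\in\Gamma\setminus\cF$. Translation multiplies the
measure $|\tau|^s|\ome_Z|$ by an entire function of $s$ without zeros. A
partition of unity and Lemma \ref{slices}(ii) show that
$\zeta_{\cF}(s,\Phi)$ has a pole of order at most $k'(\cF)$ at $s_1$. This
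proves the proposition if $O$ is empty.

Now let $\Phi$ be arbitrary and let $\nu$ be a transversal grading. A
change of variables and (\ref{AN}) give
$$
\big(q^{A(\nu)+sN(\nu)}-1\big)\,\zeta_{\cF}(s,\Phi)
=\zeta_{\cF}\big(s,\Phi\circ\nu(\varpi)-\Phi\big).
$$
The test function on the right vanishes on $O(F)$. So the right hand side
has a pole of order at most $k'(\cF)$. Choosing $\nu$ with $N(\nu)\ne0$,
the factor on the left has only simple zeros, and we get
$k(\cF)\le k'(\cF)+1$. If $k(\cF)>k'(\cF)$, the factor must vanish at $s_1$
for every transversal $\nu$. Taking absolute values gives (\ref{linear}),
and $\cF$ is resonant by Lemma \ref{gradings}.
\end{proof}

By descending induction on the faces we obtain

\begin{corollary}\label{chain}
If $\zeta_Y(s,\Phi)$ has a pole of order $k\ge1$ at $s_1$, then there are
faces $\cF_1\subsetneq\dots\subsetneq\cF_k$, all critical at $\Re s_1$.
\end{corollary}

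\section{Roots of the Bernstein--Sato polynomial: General case}

In this section we work over $\bc$, and $\cF$ is a face resonant at $s_0$.
We shall take the radial part of the equation (\ref{def-b}) on its slice.

Let $S=[L,L]$. By (R1) the semi-invariants on $Z^\circ$ have no zeros.
Their weights form a lattice $\Xi$, and we let $e^\mu$, $\mu\in\Xi$, be the
semi-invariant with value $1$ at a fixed base point. The $e^\mu$ form a
basis of $\bc[Z^\circ]^S$. This is therefore the coordinate ring of the
torus $T=\operatorname{Hom}(\Xi,\bc^*)$, and the map $Z^\circ\to T$ is
surjective. Put
\begin{equation}\label{def-m}
m=m(\cF)=\operatorname{rank}\Xi-\dim\cF .
\end{equation}
We have $m\ge1$, because $\tau\in\Xi$ and $\tau\notin\br\cF$.

Choose generators $e^{\gamma_1},\dots,e^{\gamma_l}$ of the algebra
$\bc[Z]^S$, and let
$$
\sigma=\{v\in\operatorname{Hom}(\Xi,\br):v(\gamma_j)\ge0,\ j=1,\dots,l\}.
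$$
The largest linear subspace in the cone spanned by the $\gamma_j$ is
spanned by the weights of units, so it is $\br\cF$. Hence $\dim\sigma=m$.
Every element of $\Xi$ becomes a sum of $\gamma_j$'s after adding a
multiple of $\tau$. Hence
\begin{equation}\label{positive}
v(\tau)>0\qquad\text{for all } v\in\sigma\setminus\{0\}.
\end{equation}

Write $\Omega=Y_{\Del_\delta}=U\times Z$, and let $L$ act on it through the
second factor only. Let $u_i$ be exponential coordinates on $U$, in which
$du$ is constant. Let $y$ be the map on $\Omega$ with components $u_i$ and
$e^{\gamma_j}$. Denote by $\cE$ the space spanned by the functions
$$
h\cdot\psi(y),\qquad h\in\bc[\Omega],\quad \psi\text{ smooth with compact
support}.
$$
Algebraic vector fields act on smooth functions by the holomorphic
derivatives. By the chain rule, those on $\Omega^\circ$ preserve
$\cE[\tau^{-1}]$.

For $\phi\in\cE[\tau^{-1}]$ let $\phi^\natural$ be its average over a
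maximal compact subgroup of $S$. We have
$(h\psi(y))^\natural=h^\natural\psi(y)$, where $h^\natural$ is the
projection of $h$ onto the $S$-invariants. For $h\in\bc[\Omega]$ this
projection is a polynomial in $y$. Thus $\phi^\natural$ is a function on
$U\times T$, which we call the \emph{radial part} of $\phi$. By (R2) the
weight $\epsilon=\chi+s_0\tau$ lies in $\br\cF\subset\Xi\otimes\br$, so
that $|e^\epsilon|$ is defined on $T$. We set
$$
I_s(\phi)=\int_{U\times T}\phi^\natural\rho_s,\qquad
\rho_s=|e^\epsilon|^2\,|\tau|^{2(s-s_0)},
$$
with Lebesgue measure in the $u_i$ and Haar measure on $T$.

\begin{lemma}\label{converge}
For $\phi\in\cE$ and $j\in\mathbb Z$, the integral $I_s(\tau^j\phi)$
converges absolutely and is holomorphic for $\Re s>s_0-j/2$. If $\psi\ge0$
and $\psi=1$ on the polydisc of radius $2$, then there is $c>0$ with
$$
I_s(\psi(y))\ge c\,(s-s_0)^{-m},\qquad s_0<s<s_0+1 .
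$$
\end{lemma}

\begin{proof}
The function $\phi^\natural$ is bounded, and is supported in a set where
all components of $y$ are bounded by some $R>1$. A semi-invariant unit of
$Z$ and its inverse are polynomials in $y$, so $|e^\epsilon|^{\pm1}$ is
bounded on this set. The map $v=-\log|\cdot|$ identifies $T$, modulo its
compact subtorus, with $\operatorname{Hom}(\Xi,\br)$. In these coordinates
our set lies over the polyhedron $v(\gamma_j)\ge-\log R$. This polyhedron
is contained in the sum of $\sigma$ and a large ball, and contains the sum
of $\sigma$ and a small ball. By (\ref{positive}) the integral of
$e^{-\beta v(\tau)}$ over it is finite for $\beta>0$, and is comparable to
$\beta^{-m}$ for $0<\beta\le2$. Both assertions follow.
\end{proof}

For an algebraic vector field $\eta$ on $\Omega^\circ$ let
$\dv_s\eta=\dv_\ome\eta+s\,\eta(\tau)/\tau$ be its divergence with respect
to $\tau^s\ome$.

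\begin{lemma}\label{stokes}
For $\phi\in\cE[\tau^{-1}]$ and $\Re s$ large,
$I_s(\eta\phi+\phi\dv_s\eta)=0$.
\end{lemma}

\begin{proof}
For $h\in\bc[\Omega^\circ]$ the expression $\eta\phi+\phi\dv_s\eta$ is the
same for the pair $(h\eta,\phi)$ as for the pair $(\eta,h\phi)$. By (R1)
the vector fields on the affine variety $\Omega^\circ$ are generated, over
its coordinate ring, by the $\partial/\partial u_i$ and the Lie algebra of
$L$. It is enough to consider these generators.

If $\eta$ is in the Lie algebra of $S$, then $\dv_s\eta=0$. Moreover
$\eta(h\psi(y))=(\eta h)\psi(y)$ and $(\eta h)^\natural=0$. So the radial
part vanishes.

If $\eta$ is one of the $\partial/\partial u_i$ or lies in the centre of
the Lie algebra of $L$, then it commutes with the averaging and induces a
translation invariant vector field on $U\times T$. Its divergence
$\dv_s\eta$ is $0$ in the first case and $(\chi+s\tau)(\eta)$ in the
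second. In both cases $\eta\rho_s=(\dv_s\eta)\rho_s$. The integrand is
therefore $\eta(\phi^\natural\rho_s)$. For $\Re s$ large both
$\phi^\natural\rho_s$ and this derivative are integrable, by Lemma
\ref{converge}. So the integral is zero.
\end{proof}

\begin{theorem}\label{root}
If $\cF$ is resonant at $s_0$, then $(s-s_0)^{m(\cF)}$ divides
$b_{\fa}(s)$.
\end{theorem}

\begin{proof}
Put $\theta=\sum_it_i\partial_{t_i}$. Transposition with respect to
$\ome_X\wedge dt$ is an anti-automorphism of $\cD$ preserving the degree.
It takes $-\sum\partial_{t_i}t_i$ to $\theta$, and $\hat\eta$ to
$-\hat\eta-\dv\eta$. We transpose (\ref{def-b}) and then substitute
$\tau t_i$ for $t_i$ and $\tau^{-1}\partial_{t_i}$ for $\partial_{t_i}$.
The result is an identity
\begin{equation}\label{transposed}
b_{\fa}(\theta)=\tau P_1+\sum_i(\tau t_i-f_i)Q_i
+\sum_\alpha(\tilde\eta_\alpha+\dv\eta_\alpha)R_\alpha .
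\end{equation}
Here $P_1\in\cD[\tau]$, the $Q_i$ and $R_\alpha$ are in
$\cD[\tau,\tau^{-1}]$, the $\eta_\alpha$ are vector fields on $X$, and
$\tilde\eta=\eta+\tau^{-1}\sum_i\eta(f_i)\partial_{t_i}$. The vector fields
$\tilde\eta$ and $\tau\partial_\tau-\theta$ on $\mathbb A^\circ$ are
tangent to $Y^\circ$. In the coordinates $Y^\circ=X\times\Gm$ they are
$\eta$ and $\tau\partial_\tau$, whose divergences $\dv_s$ are $\dv\eta$
and $s$.

The set $\Omega$ is closed in a principal open subset $\mathbb A'$ of
$\mathbb A$. Extend $y$ to a regular map $\hat y$ on $\mathbb A'$. Let
$\psi$ be as in the second part of Lemma \ref{converge} and put
$\Psi=\psi(\hat y)$. For any algebraic differential operator $Q$ on
$\mathbb A$, the chain rule shows that the restriction of $Q\Psi$ to
$\Omega$ belongs to $\cE$. We write $I_s(Q\Psi)$ for the integral of this
restriction.

Let $\Re s$ be large and apply (\ref{transposed}) to $\Psi$. The first sum
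vanishes on $Y$, and the second has integral zero by Lemma \ref{stokes}.
Hence
$$
I_s(b_{\fa}(\theta)\Psi)=I_s(\tau P_1\Psi).
$$
Lemma \ref{stokes} for the field $\tau\partial_\tau-\theta$ gives also
$$
I_s(\theta^{j+1}\Psi)=sI_s(\theta^j\Psi)
+I_s(\tau\partial_\tau\theta^j\Psi),\qquad j\ge0 .
$$
Combining these formulas we find finitely many $\phi_j\in\cE$ with
$$
b_{\fa}(s)\,I_s(\Psi)=\sum_js^jI_s(\tau\phi_j).
$$
By Lemma \ref{converge} and analytic continuation this holds for
$\Re s>s_0$, and the right hand side is holomorphic for
$\Re s>s_0-\frac12$. As $s$ decreases to $s_0$ we have
$I_s(\Psi)\ge c(s-s_0)^{-m}$. Therefore $b_{\fa}(s)=O((s-s_0)^m)$.
\end{proof}

Since $m(\cF)\ge1$, Lemma \ref{zeta-Y}, Corollary \ref{chain} and Theorem
\ref{root} together prove our main result.

\begin{theorem}\label{main}
Let $X$ and $\fa$ be as in Section 2; for instance, let $\fa$ be any
nonzero invariant ideal on a multiplicity free space and $F$ any $p$-adic
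field. For every test function $\varphi$, the real part of each pole of
$\zeta_{\fa}(s,\varphi)$ is a root of $b_{\fa}(s)$. The same is true for
the poles of $\zeta_Y(s,\Phi)$.
\end{theorem}

\begin{corollary}
Let $\fa$ be a nonzero invariant ideal on a multiplicity free space, with
generators $f_i$ having integer coefficients. Then {\rm(A)} holds for the
single polynomial $g=\sum_iw_if_i(x)$, where the $w_i$ are new variables
and the integration is over the integral points. Moreover, every pole of
the topological zeta function of $\fa$ is a root of $b_{\fa}$.
\end{corollary}

\begin{proof}
By \cite[Theorems 1.1 and 1.4, Remark 3.1]{Mu} we have
$b_g=(s+1)b_{\fa}$, and the $p$-adic and topological zeta functions of $g$
are those of $\fa$ multiplied by $(1-q^{-1})/(1-q^{-1-s})$ and by
$1/(s+1)$ respectively. This gives the first assertion.

Let $s_0$ be a pole of the topological zeta function of $\fa$, and choose
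$k\ge1$ with $s_0/k\ne-1$. Let $g_k$ be formed as above from the products
of $k$ generators. Passing from $\fa$ to $\fa^k$ replaces $s$ by $ks$ in
both zeta functions. So $s_0/k$ is a pole of the topological zeta function
of $g_k$. By \cite[Th\'eor\`eme 2.2]{DL}, each such pole is a pole of the
$p$-adic zeta function over a suitable field $F$. Thus $s_0$ is a pole of
$\zeta_{\fa}$ over $F$, and Theorem \ref{main} applies.
\end{proof}

\section{Multiplicities of the roots: Hermitian case}

Let now $V$ be the Jordan triple of a bounded symmetric domain, which may
be reducible. Let $K$ be the connected isotropy group of the origin and $G$
the split form of its complexification. For the polydisc, $G$ is a torus
and the invariant ideals are the monomial ideals. We refer to \cite{Loos},
\cite{FK} and \cite{FK-book} for the facts recalled below.

Fix a frame $e_1,\dots,e_r$, numbered so that each simple factor of $V$
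occupies an interval of indices. Let $W$ be the group of permutations
preserving these intervals. A vector in $\br^r$ is \emph{dominant} if it is
non-increasing on each interval. Every $z\in V$ is $K$-conjugate to an
element $\sum x_je_j$ of the Cartan subspace with $x_j\ge0$. If $j$ belongs
to a simple factor with root multiplicities $a,b$ and last index $r'$, we
put
\begin{equation}\label{kappa}
\kappa_j=1+b+a(r'-j).
\end{equation}
The vector $\kappa$ is strictly decreasing on each interval. For example,
$(a,b)$ is $(2,b)$ for $r\times(r+b)$ matrices, $(1,0)$ for symmetric
matrices, and $(4,0)$ or $(4,2)$ for skew-symmetric matrices.

The Schmid decomposition is $\bc[V]=\bigoplus\cP_{\n}$, the sum being over
the dominant $\n\in\mathbb Z_{\ge0}^r$. The eigenfunction $\Del_{\n}$ in
$\cP_{\n}$ restricts to $x^{\n}$ on the Cartan subspace. We identify the
weight of $\Del_{\n}\tau^j$ with $(\n,j)\in\br^{r+1}$, and let $W$ act on
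the first component.

Let $K_{\n}(z,z)=\sum|h(z)|^2$, summed over an orthonormal basis of
$\cP_{\n}$ for the Fock norm. This is a $K$-invariant polynomial. Its
Chevalley restriction is a positive multiple of the product, over the
simple factors, of the Jack polynomials of parameter $2/a$ in the variables
$x_j^2$; see \cite{FK}, \cite[Chapter XI]{FK-book} and \cite{Z}. This
product contains the monomials with exponents in $W\n$. All its
coefficients are nonnegative, and all its exponents lie in the convex hull
of $W\n$ \cite[VI.10]{Mac}, \cite{KS}. Consequently
\begin{equation}\label{jack}
C^{-1}\max_{w\in W}x^{2w\n}\le K_{\n}(z,z)\le C\max_{w\in W}x^{2w\n},
\qquad z\in V,
\end{equation}
with a constant $C$ depending on $\n$.

Suppose that $\fa$ is generated by the spaces $\cP_{\m}$, with $\m$ in a
finite set. Let $\Pi$ be the sum of $\br_{\ge0}^r$ and the convex hull of
all the $w\m$. Let
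$$
\widehat{\cK}=\{(\n,j)\in\br_{\ge0}^r\times\br:\ \n\in|j|\Pi\ \text{ if }
j<0\}.
$$
It is a $W$-invariant convex polyhedral cone.

\begin{lemma}\label{cone}
The cone $\cK$ is the dominant part of $\widehat{\cK}$.
\end{lemma}

\begin{proof}
The assertion is clear for $j\ge0$. Let $\n$ be a signature and $k\ge1$. By
(\ref{jack}), the condition $\n\in k\Pi$ is equivalent to an estimate
$$
K_{\n}(z,z)\le C\Big(\sum_{\m}K_{\m}(z,z)\Big)^k
$$
on bounded sets. By the analytic criterion for integral dependence
\cite{LT}, this holds if and only if $\cP_{\n}$ lies in the integral
closure of $\fa^k$. Equivalently, $\Del_{\n}\tau^{-k}$ lies in the
normalization of $\cR$. The normalization is a finite $\cR$-module. Its
invariants under a maximal unipotent subgroup then form a finite module
over those of $\cR$ \cite{Gr}. Thus the two algebras have the same weight
cone.
\end{proof}

Let $\cF$ be a face and $\delta=(\mathbf d,j)$ a point of its relative
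interior. The stabilizer $W_{\cF}$ of $\delta$ fixes $\cF$ pointwise. Its
orbits on the indices are intervals, which we call \emph{blocks}. Let
$\kappa_{\cF}$ be the average of $\kappa$ over $W_{\cF}$. Let $\cG_{\cF}$
be the space of $W_{\cF}$-invariant linear forms on $\br^{r+1}$ which
vanish on $\cF$.

\begin{lemma}\label{blocks}
A face $\cF$ with $\tau\notin\cF$ is resonant at $s_0$ if and only if all
$d_i$ are positive and $(\kappa_{\cF},s_0)\in\br\cF$. In this case
$m(\cF)=\dim\cG_{\cF}$, and $\nu(\kappa,s_0)=0$ for all $\nu\in\cG_{\cF}$.
\end{lemma}

\begin{proof}
The isomorphism of Theorem \ref{lst} for $V$ and $\Del_{\mathbf d}$ is the
block Gauss decomposition. The slice $Z^\circ$ is thus the product of
$\bc^*$, with coordinate $\tau$, and one factor for each block $I$. If
$\mathbf d$ vanishes on $I$, the factor is a nonzero vector space on which
$L$ acts linearly, and (R1) fails. Otherwise it is the set of invertible
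elements of the Peirce $2$-space $V_I$ of $\sum_{i\in I}e_i$. This is a
simple Jordan algebra of rank $|I|$.

Suppose all $d_i>0$. Then $L$ acts on $\prod V_I$ through the product of
the connected structure groups, so (R1) holds. The lattice $\Xi$ is
generated by the weights of $\tau$ and of the determinants $\det_I$. It
therefore spans the $W_{\cF}$-fixed subspace of $\br^{r+1}$, and
$m(\cF)=\dim\cG_{\cF}$. The Jacobian of the Gauss decomposition gives, up
to a constant,
$$
\ome_Z=\prod_I\det{}_I(z_I)^{\,b+a\,n_I}\,dz_I\wedge\frac{d\tau}{\tau},
$$
where $n_I$ is the number of indices following $I$ in its simple factor.
The form $dz_I$ transforms as the power of $\det_I$ with exponent
$\dim V_I/|I|=1+\frac a2(|I|-1)$. The sum of the two exponents is the mean
of (\ref{kappa}) over $I$. Hence $\chi=(\kappa_{\cF},0)$, and (R2) is the
stated condition. The last assertion follows from the invariance of $\nu$.
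\end{proof}

\begin{proposition}\label{monotone}
If $\cF\subsetneq\cF'$ are both critical at $s_0$, then $m(\cF')<m(\cF)$.
\end{proposition}

\begin{proof}
We prove first that $\cG_{\cF'}\subset\cG_{\cF}$. Write $W'=W_{\cF'}$,
which is a subgroup of $W_{\cF}$. Let $\delta'=(\mathbf d',j')$ be in the
relative interior of $\cF'$. The $W'$-fixed part $\cK'$ of $\cK$ is a
polyhedral cone having $\cF'$ as a face. So $\cG_{\cF'}$ is spanned by
those of its elements which are nonnegative on $\cK'$. Let $\nu$ be one of
them, and write $\nu(\n,j)=\sum v_in_i+v_0j$.

Let $\mu\in\widehat{\cK}$. The $W'$-average of $\delta'+\varepsilon\mu$
lies in $\widehat{\cK}$, and it is dominant for small $\varepsilon>0$. By
Lemma \ref{cone} it belongs to $\cK'$. Since $\nu(\delta')=0$ we get
$\nu(\mu)\ge0$. Take for $\mu$ the image of $\delta'$ under the
transposition of two adjacent indices $i,i+1$ in one simple factor. Then
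$$
(v_{i+1}-v_i)(d_i'-d_{i+1}')\ge0 .
$$
If $d_i'=d_{i+1}'$ we have $v_i=v_{i+1}$ by invariance. Thus $v$ is
non-decreasing on each simple factor.

The $W_{\cF}$-average $\bar\nu$ of $\nu$ agrees with $\nu$ on $\cF$, so it
lies in $\cG_{\cF}$. Lemma \ref{blocks} for the two faces gives
$\nu(\kappa,s_0)=0=\bar\nu(\kappa,s_0)$. That is,
$$
0=\sum_i(v_i-\bar v_i)\kappa_i
=\sum_I\frac1{|I|}\sum_{\substack{i,i'\in I\\ i<i'}}
(v_i-v_{i'})(\kappa_i-\kappa_{i'}),
$$
where $I$ runs over the blocks of $\cF$. Every term on the right is
nonpositive and $\kappa_i>\kappa_{i'}$. Hence $v$ is constant on these
blocks, and $\nu=\bar\nu\in\cG_{\cF}$.

Suppose now that $\cG_{\cF'}=\cG_{\cF}$. Choose
$\lam=(\n,j)\in\Gamma\cap\cF'$ outside $\cF$, and let
$\bar\lam=(\bar\n,j)$ be its $W_{\cF}$-average. Every form in $\cG_{\cF}$
vanishes at $\lam$, and hence at $\bar\lam$. So $\bar\lam\in\br\cF$. After
replacing $\lam$ by a multiple, $e^{\bar\lam}$ is a unit on $Z=Z_{\cF}$.
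The component of $\bc[Z]$ generated by $\Del_\lam$ is $\tau^j$ times the
Schmid component of signature $\n$ of the triple $\prod V_I$. We apply
(\ref{jack}) to this triple, together with the inequality
$x^{\bar\n}\le\max_{w\in W_{\cF}}x^{w\n}$, and obtain
$$
|e^{\bar\lam}|^2\le C\sum|h|^2\qquad\text{on } Z^\circ(\bc),
$$
the sum being over a basis of that component. By continuity this holds on
$Z(\bc)$. The component has therefore no common zero, although $\Del_\lam$
is not a unit. So the core of $\cF$ is empty, contrary to the assumption.
\end{proof}

\begin{theorem}\label{main-herm}
Let $V$ be the Jordan triple of a bounded symmetric domain and $\fa$ a
nonzero invariant ideal. Let $F$ be any $p$-adic field and $\varphi$ any
test function. If $\zeta_{\fa}(s,\varphi)$ has a pole of order $k$ at
$s_1$, then $(s-\Re s_1)^k$ divides $b_{\fa}(s)$.
\end{theorem}

\begin{proof}
Take the faces $\cF_1\subsetneq\dots\subsetneq\cF_k$ of Corollary
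\ref{chain}. By Proposition \ref{monotone},
$m(\cF_1)>\dots>m(\cF_k)\ge1$. Thus $m(\cF_1)\ge k$, and we apply Theorem
\ref{root} to $\cF_1$.
\end{proof}

Lemmas \ref{cone} and \ref{blocks} make the roots in Theorem \ref{root}
explicit in terms of the polyhedron $\Pi$.

\begin{example}\label{example}
Let $V$ be a simple Jordan algebra of dimension $d$ and rank $r$, with
determinant $\Del$. Let $1\le u\le r$.

For $\fa=(\Del)$ we have $\Pi=(1,\dots,1)+\br_{\ge0}^r$. The equations
$n_{r-u+1}=\dots=n_r=-j$ define a face which is resonant at
$s_0=-1-\frac a2(u-1)$. These are the zeros of the $r$ linear factors in
the eigenvalue of the Cayley--Capelli operator on the constants
\cite[Lemma 4.3]{Z}.

Let next $\fa=(\Del)+\mathfrak m^k$, where $\mathfrak m$ is the ideal of
the origin and $k>r$. Take $v=(1,\dots,1,t,\dots,t)$, with
$t=1+(k-r)/u$ repeated $u$ times. The form $\langle v,\n\rangle+kj$ is
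nonnegative on $\cK$. Its zero set is a face with $m=1$, resonant at
$s_0=-\langle v,\kappa\rangle/k$. Hence $b_{\fa}$ vanishes at the $r$
points
$$
-\frac1k\Big(d+(k-r)\big(1+\tfrac a2(u-1)\big)\Big),\qquad u=1,\dots,r,
$$
which tend to the previous ones as $k\to\infty$.
\end{example}

\begin{remark}
Proposition \ref{monotone} is the only step in the proof of (B) where the
Jordan structure enters. For a general multiplicity free space we know that
the order of a pole is at most the length of a chain of critical faces, and
that the multiplicity of the root is at least each of the numbers $m(\cF)$.
We have not been able to compare these two bounds in general.
\end{remark}

\section*{Appendix: Smooth spherical varieties}

Let $X$ be any smooth spherical $G$-variety over $\overline{\mathbb Q}$,
not necessarily affine, and let $\fa$ be a nonzero invariant sheaf of
ideals. Its Bernstein--Sato polynomial is the least common multiple of the
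local ones. A zeta function of $\fa$ is defined by choosing an affine open
set, a volume form and generators of $\fa$ on it, and a test function. We
show that \emph{there is a number field $F_0$ such that {\rm(A)} holds for
all these zeta functions over every $p$-adic field $F\supset F_0$.}

By the local structure theorem for spherical varieties (\cite{BLV},
\cite[Section 15]{Tim}), each $G$-orbit meets an open set $U\times X'$ of
the following kind. The group $U$ is the unipotent radical of a parabolic
subgroup with Levi subgroup $L$, and $X'$ is an affine spherical
$L$-variety. The derived group $[L,L]$ acts trivially on the unique closed
$L$-orbit $L/H$ in $X'$. Here $X'$ is smooth, and $\fa$ is the pull-back of
an $L$-invariant ideal $\fa'$ on $X'$. Thus $b_{\fa'}$ divides $b_{\fa}$.

Since $H\supset[L,L]$, every character of $H$ extends to $L$. So the
canonical bundle of $X'$ has a nonzero semi-invariant section over $L/H$.
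By complete reducibility it extends to a semi-invariant section over $X'$.
The zero set of the extension is closed and invariant and does not meet the
closed orbit, so it is empty. Hence $X'$ satisfies the assumptions of
Section 2.

Finitely many translates of such open sets cover $X$. Choose $F_0$ so that
all these data are defined over it and the groups $L$ are split. By a
partition of unity we may suppose that the test function is supported in
one of the sets $U\times X'$. The Rees scheme does not depend on the
generators, and the ratio of two volume forms has locally constant absolute
value. The proof of Lemma \ref{zeta-Y}, followed by integration over $U$,
therefore writes the zeta function as an integral $\zeta_Y(s,\Phi)$ for the
pair $(X',\fa')$. The assertion follows from Theorem \ref{main}.

\end{document}
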